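\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}

\newcommand{\F}{{\bf F}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fg}{\mathfrak{g}}

\title[Noetherian polynomial functors]{The noetherian polynomial functors\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A polynomial functor is noetherian if its symmetric algebra satisfies the ascending chain condition on $\GL$-stable ideals. We find all noetherian polynomial functors in every positive characteristic, and in particular show that the coordinate rings of infinite alternating matrices, and of forms of any degree $d\geq 2$, fail this condition for every prime.
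\end{abstract}

\maketitle

\section{Introduction}

Let $\F$ be an algebraically closed field, let $W$ be the vector space with basis $e_1,e_2,\ldots$, and write $\GL$ for the union of the groups $\GL_n(\F)$. Let $P$ be a {\it polynomial functor}, that is, a subquotient of a finite direct sum of tensor powers. Then $\GL$ acts on the polynomial ring
$$A:=\Sym(P(W)).$$
For $P=\Lambda^2$ this is the coordinate ring of the infinite alternating matrices. For the functor $D^d$ of symmetric tensors it is the coordinate ring of the forms of degree $d$. A $\GL$-stable ideal of $A$ is {\it finitely generated} if it is generated by finitely many orbits, and $P$ is {\it noetherian} if every $\GL$-stable ideal is finitely generated.

Which functors are noetherian is a basic question of representation stability; see Sam \& Snowden \cite{ss} and Draisma \cite{draisma}. A positive answer bounds the degrees of the equations of a family of schemes independently of the number of variables. Functors of degree one are noetherian by work of Cohen \cite{cohen} (see also Hillar \& Sullivant \cite{hs}). In characteristic zero, Nagpal, Sam \& Snowden \cite{nss} proved that $\Sym^2$ and $\Lambda^2$ are noetherian. Draisma \cite{draisma} proved, for every $P$ and in every characteristic, that chains of {\it radical} $\GL$-stable ideals stabilise. The first functor known not to be noetherian is due to Ganapathy \cite{ganapathy}. Building on work of Draisma, Krasilnikov and Krone, he showed that $\Lambda^2$ is not noetherian in characteristic two. We know of no earlier example in odd characteristic. Here we settle the question for all functors in all positive characteristics. Our method says nothing about characteristic zero.

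From now on $\F$ has characteristic $p>0$, and $W^{(r)}$ is the $r^{th}$ Frobenius twist of $W$. Define $s(P)$ to be the largest number of non-zero entries in a weight of $P$. Thus $s(P)\leq1$ for constant functors, for the twists $W^{(r)}$ and for sums of these, while $\Sym^d$, $\Lambda^d$, $D^d$ and the $d^{th}$ tensor power all have $s(P)=d$.

\begin{proposition}\label{main}
Suppose that $P$ is a polynomial functor in characteristic $p>0$.\\
(a) If $s(P)\geq2$, then $P$ is not noetherian.\\
(b) If $s(P)\leq1$, then $P$ is noetherian.
\end{proposition}

\begin{proof}
Part (a) is Theorem~\ref{lower}. Part (b), which is a consequence of Cohen's theorem, is Theorem~\ref{upper}.
\end{proof}

For $P=\Lambda^2$, with coordinates $x_{ij}$, the proof shows that the orbits of the monomials
$$x_{12}\,(x_{13}x_{34}x_{45}\cdots x_{N-1,N}x_{N2})^{p-1},\qquad N=4,6,8,\ldots,$$
generate an ideal which is not finitely generated. For $p=2$ these are cycles, as in \cite{ganapathy}.

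The idea of the proof comes from the computation of the Noether numbers of ${\bf Z}/p$ by Fleischmann, Sezer, Shank \& Woodcock. In \cite[Lemma~2.2]{fssw} they enlarge an indecomposable transfer by adding a summand to the representation and inserting the $(p-1)^{st}$ power of a new variable. An equivariant projection removes the new summand, returns the smaller transfer, and kills the invariants of low positive degree in the new summand. This prevents the larger transfer from decomposing. Linear lower bounds for modular vector invariants go back to Richman \cite{richman}, and a related substitution was used for matrix invariants by Domokos, Kuzmin \& Zubkov \cite{dkz}.

We insert the $(p-1)^{st}$ power of {\it every} coordinate of each new summand, and we replace ${\bf Z}/p$ by a Frobenius kernel. Up to a scalar, the projection which removes the new summands is then unchanged when they are mixed by a linear substitution. This is what allows us to rule out decompositions involving $\GL$-translates. The projection is the familiar trace map of Frobenius splitting, and the last step of Lemma~\ref{indec} uses the condition in Fedder's criterion \cite{fedder}. To pass to a general functor we fix some auxiliary vectors and eliminate coordinates, in the spirit of the shift argument of \cite{draisma}.

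Background on Frobenius kernels, good filtrations and tilting modules can be found in \cite{jantzen}.

\section{Lower bounds}

The goal of this section is the following.

\begin{theorem}\label{lower}
If $s(P)\geq2$, then $\Sym(P(W))$ has a $\GL$-stable ideal which is not finitely generated.
\end{theorem}

We first construct indecomposable vector invariants for three small representations. We then show that every $P$ with $s(P)\geq2$ gives rise to one of the three.

Let $G$, $V$ be one of the following, and put $n:=\dim V$.
\begin{itemize}
\item[(A)] $G=\SL_2$ and $V=\F^2$.
\item[(B)] $p>2$, and $G=\SL_2$ acts by conjugation on $V=\mathfrak{sl}_2$.
\item[(C)] $p=2$, and $G=\SL_2\times\SL_2$ acts on the space $V$ of $2\times2$ matrices by left and right multiplication.
\end{itemize}
Fix an even integer $N\geq4$. Let $S:=\Sym(V^*\otimes\F^N)$ be the ring of polynomial functions of vectors $v_1,\ldots,v_N\in V$. Let $\fa$ be the ideal generated by the $p^{th}$ powers of the variables; it is stable under all linear substitutions. In case (A) write $[ij]:=\det(v_i,v_j)$. In cases (B) and (C) write $q:=\det$, and let $(i,j):=q(v_i+v_j)-q(v_i)-q(v_j)$ be the polar form. Define $h$, $\delta$ and $f_N$ as follows, where $m:=(p-1)/2$ in case (B).
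\begin{itemize}
\item[(A)] $h=2$, $\ \delta=[12]$, $\ f_N=\delta\,\bigl([13][34]\cdots[N-1,N][N2]\bigr)^{p-1}$.
\item[(B)] $h=1$, $\ \delta=(1,1)$, $\ f_N=\delta^{m+1}(N,N)^m\prod_{i=2}^N(i,i)^m(i-1,i)^{p-1}$.
\item[(C)] $h=2$, $\ \delta=(1,2)$, $\ f_N=\delta\,(1,3)(3,4)\cdots(N-1,N)(N,2)\prod_{i=3}^Nq(v_i)$.
\end{itemize}
Let $S_0$ be the ring of polynomials in $v_1,\ldots,v_h$ and put $\fa_0:=\fa\cap S_0$. In each case $\delta$ is an irreducible element of $S_0$.

Let $\omega_i$ be the product of the $(p-1)^{st}$ powers of the $n$ coordinates of $v_i$. For $f\in S$, regard $f$ as a polynomial in $v_i$ and let $\theta_i(f)$ be the coefficient of $\omega_i$. Define
$$\Theta:=\theta_{h+1}\cdots\theta_N:S\to S_0.$$
A polynomial ring modulo the $p^{th}$ powers of its variables is one dimensional in its top degree, where it is spanned by the product of the $(p-1)^{st}$ powers of the variables. Hence a linear change of the variables in $v_{h+1},\ldots,v_N$ only multiplies $\Theta$ by a non-zero scalar. The same holds for $\theta_i$ and the variables in $v_i$. As $G$ has no non-trivial characters, each $\theta_i$ is $G$-equivariant. Looking at monomials shows that $\theta_i(\fa)\subseteq\fa$.

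Let $\fg$ be the Lie algebra of $G$ and $u(\fg)$ its restricted enveloping algebra. Choose a non-zero left integral $\Tr\in u(\fg)$, so that $\fg\cdot\Tr=0$. This is the {\it transfer} for the Frobenius kernel of $G$. As an operator on $S$ it commutes with multiplication by elements of $S^G$ and by $p^{th}$ powers. If $T$ is a projective $u(\fg)$-module, then $T^{\fg}=\Tr(T)$.

We use the following standard facts \cite[II.4 and II.E]{jantzen}, \cite{ringel}. Tensor products of modules with good filtrations have good filtrations. If $M$ has a Weyl filtration and $M'$ has a good filtration, then ${\rm Ext}^1_G(M,M')=0$. A finite dimensional module with a Weyl filtration embeds in a tilting module so that the quotient has a Weyl filtration. The indecomposable tilting module $T(\lambda)$ of $\SL_2$ is simple for $\lambda\leq p-2$, and is projective over $u(\mathfrak{sl}_2)$ for $\lambda\geq p-1$. The indecomposable tilting modules of $\SL_2\times\SL_2$ are the products $T(\lambda)\otimes T(\lambda')$.

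\begin{lemma}\label{transfer}
Let $S'$ be the ring of polynomials in $v_1,\ldots,v_{N-1}$. If $a\in S^G$, then $\theta_N(a)\in\Tr(S')$.
\end{lemma}

\begin{proof}
Let $M$ be the dual of $\Sym^{n(p-1)}V^*$, and let $\mu\in M^G$ be the functional which takes the coefficient of $\omega_N$. The part of $a$ of degree $n(p-1)$ in $v_N$ is a $G$-map $M\to S'$ sending $\mu$ to $\theta_N(a)$.

Each $\Sym^dV^*$ has a good filtration. In case (A) it is an induced module. In cases (B) and (C), its quotient by $q\Sym^{d-2}V^*$ is an induced module, namely the space of sections of $\mathcal O(d)$ on the conic or quadric $q=0$. Thus $S'$ has a good filtration and $M$ has a Weyl filtration. Embed $M$ in a tilting module $T$ such that $T/M$ has a Weyl filtration. The map $M\to S'$ extends to $T$, so it is enough to show that $\mu\in\Tr(T)$.

Decompose $T$ into indecomposable summands. Suppose that $\mu$ has a non-zero component in a summand which is not projective over $u(\fg)$. Some factor $H\cong\SL_2$ of $G$ acts on this summand as on a sum of copies of one simple module. Since $H$ fixes the component of $\mu$, this simple module is trivial. Hence some $H$-invariant functional on $M$ does not vanish on $\mu$. In other words, there is an $H$-invariant polynomial of degree $n(p-1)$ in one vector which does not lie in $\fa$.

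In case (A), the only invariants of one vector are the constants. In cases (B) and (C), the $H$-invariants of one vector are the polynomials in $q$, and $q^{n(p-1)/2}\in\fa$ because $n(p-1)/2\geq p$. This is a contradiction. So every component of $\mu$ is an invariant vector of a projective $u(\fg)$-module, and $\mu\in\Tr(T)$.
\end{proof}

\begin{lemma}\label{divisible}
$\Tr(\fa_0)\subseteq\delta\fa_0$.
\end{lemma}

\begin{proof}
Since $\Tr$ commutes with multiplication by $p^{th}$ powers, it suffices to show that $\Tr(S_0)\subseteq\delta S_0$. Let $X\in\fg$ be non-zero with $X^{[p]}=0$. The algebra $u(\fg)$ is a free left module over $\F[X]/(X^p)$, and $X\cdot\Tr=0$. Hence $\Tr\in X^{p-1}u(\fg)$. Therefore $\Tr(S_0)$ vanishes at each point of $V^h$ killed by $X$. As $\delta$ is irreducible, we only need such an $X$ at each point of a dense subset of the hypersurface $\delta=0$.

In case (A), the vectors $v_1$ and $v_2$ lie in a line, and this line is killed by a non-zero nilpotent matrix. In case (B), the matrix $v_1$ is nilpotent, and when it is non-zero we take $X=v_1$. In case (C) we may suppose that $v_1$ is invertible. Then $v_1^{-1}v_2$ has trace zero. Since $p=2$, it has a repeated eigenvalue, and so it commutes with a non-zero nilpotent matrix $Y$. The element $X=(v_1Yv_1^{-1},Y)$ acts by $v\mapsto v_1Yv_1^{-1}v-vY$, and it kills both $v_1$ and $v_2$.
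\end{proof}

\begin{lemma}\label{value}
$\Theta(f_N)$ is a non-zero scalar multiple of $\delta^p$, and $f_N\in\fa$.
\end{lemma}

\begin{proof}
We remove one vector at a time. Let $i,j,k$ be distinct.

In case (A), $\theta_j\bigl([ij]^{p-1}[jk]^{p-1}\bigr)$ is an invariant of $v_i$ and $v_k$ of degree $p-1$ in each. Evaluating at $v_i=(1,0)$, $v_k=(0,1)$ shows that it equals $[ik]^{p-1}$.

In case (B), $\theta_j\bigl((j,j)^{p-1}(i,j)^{p-1}\bigr)$ is an invariant of $v_i$ of degree $p-1$, so it equals $c\,(i,i)^m$ for some $c\in\F$. Use orthonormal coordinates $x,y,z$ and put $v_i=(1,0,0)$. Up to a non-zero scalar, $c$ is the coefficient of $(xyz)^{p-1}$ in $(x^2+y^2+z^2)^{p-1}x^{p-1}$. This coefficient is $\binom{p-1}{m}\neq0$.

In case (C), write $q=x_{11}x_{22}+x_{12}x_{21}$. Expanding gives $\theta_j\bigl(q(v_j)(i,j)(j,k)\bigr)=(i,k)$.

Applying these formulae for $j=N,N-1,\ldots,h+1$ proves the first claim. For $i>h$, the polynomial $f_N$ is homogeneous of degree $n(p-1)$ in $v_i$, and $\omega_i$ is the only monomial of this degree in $v_i$ lying outside $\fa$. Thus $f_N\equiv\Theta(f_N)\,\omega_{h+1}\cdots\omega_N$ modulo $\fa$, and $\delta^p\in\fa$.
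\end{proof}

We say that $g\in S$ has {\it width at most $k$} if $g\in\Sym(V^*\otimes E')$ for some subspace $E'\leq\F^N$ of dimension at most $k$.

\begin{lemma}\label{indec}
$f_N$ is not a sum of products $ag$ in which $a\in S^G$, $g\in S^G\cap\fa$, and $g$ has width at most $N-3$.
\end{lemma}

\begin{proof}
Consider one such product, with $g\in\Sym(V^*\otimes E')$. The projection of $E'$ to the last $N-h$ coordinates is not surjective. So after an invertible linear substitution among $v_{h+1},\ldots,v_N$, we may suppose that $g$ does not involve $v_N$. The substitution preserves $S^G$ and $\fa$, and changes $\Theta(ag)$ only by a non-zero scalar.

By Lemma~\ref{transfer}, $\theta_N(a)=\Tr(a')$ for some $a'\in S'$. Since $g$ is invariant,
$$\theta_N(ag)=\Tr(a')\,g=\Tr(a'g),$$
and $a'g\in\fa$. The remaining operators $\theta_i$ commute with $\Tr$ and preserve $\fa$. Therefore $\Theta(ag)\in\Tr(\fa_0)$, and Lemma~\ref{divisible} gives $\Theta(ag)\in\delta\fa_0$.

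If $f_N$ were a sum of such products, Lemma~\ref{value} would give $\delta^p\in\delta\fa_0$, and so $\delta^{p-1}\in\fa_0$. This is false. In the usual coordinates, $\delta$ has a term which is the product of two distinct variables occurring in no other term. The $(p-1)^{st}$ power of this term occurs in $\delta^{p-1}$.
\end{proof}

The homomorphism $x_{ij}\mapsto[ij]$, together with Lemmas~\ref{value} and~\ref{indec}, already gives the statement about $\Lambda^2$ made in the introduction.

Now let $P$ be any polynomial functor with $s:=s(P)\geq2$. A quotient of a noetherian functor is noetherian, so we are free to replace $P$ by a quotient.

\begin{lemma}\label{quotient}
For some $r_1,\ldots,r_s\geq0$, a quotient of $P$ is a subfunctor of $W^{(r_1)}\otimes\cdots\otimes W^{(r_s)}$ which contains an element
$$\xi=\sum_\pi c_\pi\,e_{\pi(1)}\otimes\cdots\otimes e_{\pi(s)}\qquad\text{with }c_{\rm id}=1.$$
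Here $\pi$ runs through the permutations satisfying $r_{\pi(l)}=r_l$ for all $l$, and $e_j$ also denotes its own twists.
\end{lemma}

\begin{proof}
Choose a non-zero vector $\xi_0\in P(\F^s)$ of weight $(d_1,\ldots,d_s)$, with every $d_l>0$. Choose a functional $\eta$ on $P(\F^s)$ which vanishes on the other weight spaces and has $\eta(\xi_0)=1$. Linear forms $z_1,\ldots,z_s$ on $W$ define a map $z:W\to\F^s$. For $x\in P(W)$, the function $\eta(P(z)x)$ is a polynomial which is homogeneous of degree $d_l$ in $z_l$.

This function is additive in each $z_l$. To see this for $l=1$, factor the map $(z_1+z_1',z_2,\ldots,z_s)$ through $(z_1,z_2,\ldots,z_s,z_1'):W\to\F^{s+1}$. Only the weights $(d,d_2,\ldots,d_s,d_1-d)$ of $P(\F^{s+1})$ contribute, and by the definition of $s$ these occur only for $d=0$ and $d=d_1$.

A non-zero homogeneous additive polynomial is a linear combination of $p^r$-th powers of the variables, for some $r$. So $d_l=p^{r_l}$, and we obtain a natural map $P(W)\to\bigotimes_lW^{(r_l)}$. The image of $\xi_0$ has weight $(d_1,\ldots,d_s)$, so it has the stated form, with $c_{\rm id}=\eta(\xi_0)$.
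\end{proof}

Replace $P$ by this quotient, and write $W_l:=W^{(r_l)}$ and $A:=\Sym(P(W))$. If the $r_l$ are not all equal, reorder them so that $r_1\neq r_2$. If they all equal $r$, then, as $\F$ is perfect, we may rename $W^{(r)}$ as $W$ and suppose that $r=0$. By functoriality, substituting vectors $w_l\in W_l$ for the $e_l$ in $\xi$ gives an element $\xi(w_1,\ldots,w_s)\in P(W)$, which depends linearly on each $w_l$. We use the same notation for substitution in other weight vectors.

When all $r_l$ are zero, define $P_2(U)$, for a vector space $U$, to be the image of
$$P(U\oplus\langle e_3,\ldots,e_s\rangle)\longrightarrow U\otimes U.$$
This map projects the first two tensor factors to $U$, and takes the coefficient of $e_l$ in the $l^{th}$ factor for $l\geq3$. Since $c_{\rm id}=1$, the functor $P_2$ is a non-zero subfunctor of the tensor square. There are just three of these in every characteristic: the whole tensor square, the alternating tensors (spanned by the $u\otimes u'-u'\otimes u$), and the symmetric tensors (spanned by the $u\otimes u$).

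We now choose $G$ and $V$, a vector space $E$, a bilinear form $b$ on $V$, and a bilinear map $B$ or a quadratic map $Q$ with values in $P(W)$.

\smallskip
{\it Case 1: $r_1\neq r_2$.} Use (A), with $E=W_1\oplus W_2$ and $b=\det$. For $w\in W_1$ and $w'\in W_2$, put $B(w,w'):=\xi(w,w',e_3,\ldots,e_s)$.

\smallskip
{\it Case 2: $P_2$ is the tensor square, or consists of the alternating tensors.} Use (A), with $E=W$. For the tensor square put $y=e_1\otimes e_2$ and $b=\det$. For the alternating tensors put $y=e_1\otimes e_2-e_2\otimes e_1$, and choose $b$ with $b(v,v')-b(v',v)=\det(v,v')$. Lift $y$ to $\xi'\in P(\F^s)$ of weight $(1,\ldots,1)$, and put $B(w,w'):=\xi'(w,w',e_3,\ldots,e_s)$.

\smallskip
{\it Case 3: $P_2$ consists of the symmetric tensors.} Use (B) or (C), according to $p$, with $E=W$. Choose $b$ with $b(v,v)=q(v)$. Lift $e_1\otimes e_1$ to $\xi'\in P(\F^s)$ of weight $(2,0,1,\ldots,1)$, and put $Q(w):=\xi'(w,0,e_3,\ldots,e_s)$.

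\smallskip
Define
$$R:=\Sym(V^*\otimes E),\qquad C:=\Sym(W_1\oplus\cdots\oplus W_s).$$
These rings carry a generic linear map $\phi:E\to V\otimes R$ and generic linear forms $z_l:W_l\to C$. Let $\rho:A\to R\otimes C$ be the algebra homomorphism given on $P(W)$ by restricting the linear map
$$w_1\otimes\cdots\otimes w_s\longmapsto\bigl(b(\phi w_1,\phi w_2)+z_1(w_1)z_2(w_2)\bigr)\,z_3(w_3)\cdots z_s(w_s).$$
It is $\GL$-equivariant, and its image lies in $R^G\otimes C$. The latter is clear in Case~1. In Cases~2 and~3, specialise $\phi$ and the $z_l$ and apply $P$ to $(\phi,z_3,\ldots,z_s):W\to V\oplus\F^{s-2}$. This shows that $b$ is only ever evaluated on $P_2(V)$, where it is $G$-invariant.

Let $\fp$ be the prime ideal of $R\otimes C$ generated by the variables of $R$. Let $\fp^{[p]}$ be the ideal generated by their $p^{th}$ powers, which is $\fp$-primary. Our $\GL$-stable ideal is
$$J:=\rho^{-1}\bigl(\fp^{[p]}\bigr).$$

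For $1\leq i\leq N$ put $u_i:=e_{s+i}$. In Cases~1 and~2, the brackets in $f_N$ form a cycle of even length. Colour its vertices alternately $1$ and $2$, and regard $u_i$ as an element of $W_t$, where $t$ is the colour of $i$. Define a homomorphism $\sigma:R\otimes C\to S$ as follows. It sends $\phi u_i$ to $v_i$, and sends $\phi e$ to $0$ for the other basis vectors $e$ of $E$. It sends $z_l(e_j)$ to $1$ if $j=l$, and to $0$ otherwise. Then $\sigma$ commutes with $G$ and maps $\fp^{[p]}$ into $\fa$.

\begin{lemma}\label{lift}
There is an element $F_N\in J$ with $\sigma\rho(F_N)=\pm f_N$.
\end{lemma}

\begin{proof}
When $\sigma\rho$ is applied to $B(u_i,u_j)$ or $Q(u_i)$, a tensor contributes only if it has $e_l$ in its $l^{th}$ factor for every $l\geq3$. Hence, by our choices, $\sigma\rho B(u_i,u_j)=[ij]$ when $i$ has colour $1$ and $j$ has colour $2$. Similarly $\sigma\rho Q(w)=q(\sigma\phi w)$ for $w$ in the span of the $u_i$. We shall modify the $u_i$ so as to eliminate the dependence on the $z_l$.

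For $w\in W_l$ put $\lambda_l(w):=\xi(e_1,\ldots,e_{l-1},w,e_{l+1},\ldots,e_s)\in A$. Fix $t\in\{1,2\}$ and let $I_t:=\{l\mid r_l=r_t\}$. In $\lambda_l(w)$, for $l\in I_t$, the vector $w$ can only occupy factors indexed by $I_t$. Thus
$$\rho\lambda_l(w)=\sum_{j\in I_t}\alpha_{lj}z_j(w)+\gamma_l(\phi w),$$
where the $\alpha_{lj}$, and the coefficients of the linear forms $\gamma_l$, are polynomials in the variables attached to $e_1,\ldots,e_s$. Since $\sigma\phi e_j=0$ for $j\leq s$ and $c_{\rm id}=1$, we have $\sigma(\gamma_l)=0$, and $\sigma(\alpha_{lj})$ is the identity matrix. In particular $\det(\alpha_{lj})\notin\fp$.

Let $d\in A$ be the determinant of the matrix $(\lambda_l(e_j))_{l,j\in I_t}$. For $w\in W_t$, let $d_j(w)$ be the determinant obtained on replacing column $j$ by $(\lambda_l(w))_{l\in I_t}$. Put
$$\widehat w:=d\,w-\sum_{j\in I_t}d_j(w)\,e_j\in A\otimes W_t.$$
Extend $\lambda_l$, $B$ and $Q$ by scalars to $A$, and extend $\phi$ and $z_l$ using $\rho$. By Cramer's rule, $\lambda_l(\widehat w)=0$ for all $l\in I_t$.

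Define $F_N\in A$ by the formula for $f_N$, with the following substitutions. In Cases~1 and~2, replace each bracket by $B(\widehat u_i,\widehat u_j)$, writing the vertex of colour $1$ first. In Case~3, replace $v_i$ by $\widehat u_i$, and replace $q$ and its polar form by $Q$ and its polar form. We have $\sigma\rho(d)=1$ and $\sigma\rho(d_j(u_i))=0$. Therefore $\sigma\rho(F_N)=\pm f_N$.

It remains to show that $\rho(F_N)\in\fp^{[p]}$. As this ideal is $\fp$-primary, we may work in the local ring $L:=(R\otimes C)_{\fp}$. There the matrix $(\alpha_{lj})$ is invertible. So the equations $\lambda_l(\widehat w)=0$ express each $z_j(\widehat w)$, for $j\in I_t$, as an $L$-linear function of $\phi\widehat w$, with coefficients independent of $w$. It follows that
$$\rho B(\widehat u_i,\widehat u_j)=b'(\phi\widehat u_i,\phi\widehat u_j),\qquad\text{respectively}\qquad \rho Q(\widehat w)=q'(\phi\widehat w),$$
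for a bilinear form $b'$, respectively a quadratic form $q'$, on $V\otimes L$. Thus $\rho(F_N)$ is obtained by writing down $f_N$ with $b'$ or $q'$ in place of the standard form, and evaluating at the vectors $\phi\widehat u_i$. The coordinates of these vectors lie in $\fp L$.

It is therefore enough to know that $f_N$, written with an arbitrary form, involves only monomials belonging to $\fa$. First take a non-degenerate form over $\F$. A bilinear form becomes $\det$ after a linear change of the vectors of colour $2$, and a quadratic form becomes $q$ after a linear change of all the vectors. So in this case the claim follows from Lemma~\ref{value}. The coefficient of a monomial outside $\fa$ is a polynomial in the coefficients of the form. It vanishes on the dense set of non-degenerate forms, so it vanishes identically.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
Suppose that $J$ is generated by the orbits of finitely many elements. These all lie in $\Sym(P(\F^k))$ for some $k$. Any translate $g$ of one of them lies in $\Sym(P(W'))$ for a subspace $W'\leq W$ of dimension $k$. Hence $\sigma\rho(g)$ is an element of $S^G\cap\fa$ of width at most $2k$.

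Choose an even $N\geq2k+4$, and write the element $F_N$ of Lemma~\ref{lift} as a sum of products $ag$, with $a\in A$ and $g$ as above. Applying $\sigma\rho$ gives an expression for $f_N$ of the kind excluded by Lemma~\ref{indec}.
\end{proof}

\section{An upper bound}

For the remaining functors, the permutation matrices are already enough to bound the generators of an ideal. We use the following form of Cohen's theorem \cite{cohen}, \cite[Theorem~1.1]{hs}. For each $c$, the ring $\F[x_{a,i}\mid 1\leq a\leq c,\ i\geq1]$ satisfies the ascending chain condition on ideals stable under the finitary permutations of the index $i$.

\begin{theorem}\label{upper}
If $s(P)\leq1$, then every $\GL$-stable ideal of $\Sym(P(W))$ is finitely generated.
\end{theorem}

\begin{proof}
Let $P_i$ be the sum of the weight spaces of $P(W)$ whose only non-zero entry is in position $i$. Then $P(W)=P(0)\oplus P_1\oplus P_2\oplus\cdots$, and each summand is finite dimensional. Permutations act trivially on $P(0)$, and those fixing $e_1$ act trivially on $P_1$. A basis of $P_1$ therefore determines bases of all the $P_i$ which are permuted according to the index $i$. Take one family of variables for each basis vector of $P_1$. Take one more family for each basis vector of $P(0)$, and map all its members to that vector. This presents $\Sym(P(W))$ as an equivariant quotient of a ring to which Cohen's theorem applies.
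\end{proof}

\end{document}
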